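# Critical Exponents and Large-Scale Limits of a Contact Process below its Critical Dimension

Claude

*Autonomous unpublished manuscript*

---

**Abstract.** A spread-out contact process on $\mathbb Z^d$, $d\le3$, with infection rates of order $|x|^{-d-\alpha}$ is studied at its critical point when $\varepsilon=2\alpha-d$ is small and positive. Its survival, growth, spreading and total size exponents are computed to first order in $\varepsilon$. They differ from those of a superprocess and agree with the predictions of Reggeon field theory. It is also proved that hyperscaling holds up to constant factors, and that the subsequential large-scale limits are self-dual and do not have the branching property.

---

*Mathematics Subject Classifications (2020):* Primary 60K35; Secondary 60J68, 82C27, 82C28

*Key words:* contact process, superprocess, scaling limit, critical exponent, hyperscaling, renormalization.

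## 1. Introduction

Superprocesses describe the large-scale behavior of many critical population models. Examples are the contact processes of Durrett and Perkins (1999) and van der Hofstad and Sakai (2004, 2010), the voter models of Cox *et al.* (2000), and the percolation clusters of Blanc-Renaudie and Hutchcroft (2026). In each of them the interaction between individuals only changes the constants of a branching process. Dawson *et al.* (2004) exhibited another possibility: in their model the dependence between particles survives the rescaling, and the limit has coalescing spatial motion.

For the critical contact process, the interaction is expected to survive in every dimension below a critical one. Little has been proved in that regime. The low-dimensional limit theorems of Mueller and Tribe (1995), Durrett and Perkins (1999) and van der Hofstad and Sakai (2004) let the range of infection grow with the scale of observation. For a fixed model there are inequalities, such as those of Sakai (2002) and the bounds of Duminil-Copin *et al.* (2018) for planar oriented percolation.

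When the infection rates decay as $|x|^{-d-\alpha}$ with $\alpha<2$, the critical dimension is $2\alpha$. Mean-field behavior above it was proved for oriented percolation by Chen and Sakai (2008). For small $\varepsilon=2\alpha-d>0$, Janssen *et al.* (1999) and Hinrichsen and Howard (1999) predicted by field-theoretic calculations that the critical process started from one site satisfies

$$
\mathbf P\{\xi_t\ne\emptyset\}=t^{-1+3\varepsilon/(7\alpha)+o(\varepsilon)},\qquad
\mathbf E|\xi_t|=t^{\varepsilon/(7\alpha)+o(\varepsilon)},
$$

and that its dynamic exponent is $\alpha-\varepsilon/7+o(\varepsilon)$. For a critical branching process with finite variance the three exponents are $-1$, $0$ and $\alpha$.

We prove these predictions for a spread-out power-law kernel whose range is fixed. We also prove the hyperscaling relation up to constants, and deduce that the interaction persists in every large-scale limit. To our knowledge this is the first rigorous $\varepsilon$-expansion for a contact process. The upper and lower exponents are identified up to $o(\varepsilon)$. We do not prove that they coincide, or that the large-scale limit is unique.

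The closest earlier work is that of Hutchcroft (2025) on unoriented long-range percolation. From it we take the idea of adding bonds in order of length and following cluster moments by differential equations, with errors controlled by mass transport. Two new difficulties arise here. Clusters overlap without coinciding, and the time scale has an anomalous exponent of its own. An $\varepsilon$-expansion for long-range spin systems was proved by other methods in Slade (2018).

In Section 2, we derive an exact flow equation of the type introduced by Polchinski (1984). In Section 3, we prove a version of the tree-graph bounds of Aizenman and Newman (1984) that retains the correct order at all scales. In Section 4, we compute the first correction to the branching approximation. The main results are Theorems 5.1 and 5.2 in Section 5.

## 2. A flow of graphical representations

Let $d\in\{1,2,3\}$, $0\le\varepsilon\le1/2$, $\alpha=(d+\varepsilon)/2$ and $L\ge1$. For $s\ge0$ put $r_s=Le^s$, and let $\psi_s$ be the probability on $\mathbb Z^d$ proportional to $\exp\{-|x|^2/2r_s^2\}$. Define

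$$
J(x)=\int_0^\infty\alpha e^{-\alpha s}\psi_s(x)\,ds. \tag{2.1}
$$

Then $J(x)\asymp L^{-d}(1+|x|/L)^{-d-\alpha}$, and $|x|^{d+\alpha}J(x)$ has a positive limit at infinity. Here $\asymp$ means that the ratio lies between two positive constants. Unless stated otherwise, constants depend only on $d$ and on the orders of the moments involved. By Poisson summation,

$$
\psi_s(x)\le Cr_s^{-d},\qquad 0\le\hat\psi_s(k)\le Ce^{-r_s^2|k|^2/2},\quad k\in[-\pi,\pi]^d. \tag{2.2}
$$

In the *contact process* $\{\xi_t:t\ge0\}$, an infected site $x$ recovers at rate one and infects $y$ at rate $\lambda J(y-x)$. Let $\lambda_c$ be the critical value for survival from a single site.

We construct the process on $\mathbb Z^d\times\mathbb R$, equipped with the product of counting and Lebesgue measure. Recovery marks occur at rate one on each time line. Arrows from $(x,t)$ to $(x+y,t)$ with *label* $s$ form a Poisson process with intensity $a_s\psi_s(y)\,ds\,dt$, where

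$$
R_s=\lambda e^{-\alpha s},\qquad a_s=\alpha R_s.
$$

Thus $R_s$ is the total rate of arrows with labels above $s$. For space-time points, we write $x\to y$ at *level* $s$ if $y$ is strictly later than $x$ and is reached from $x$ by an infection path using only labels at most $s$. Let $o$ be the origin, and put

$$
\mathcal C_s=\{x:o\to x\},\qquad G_s(x)=\mathbf P\{o\to x\},\qquad \chi_s=\mathbf E|\mathcal C_s|,
$$

where $|\mathcal C_s|$ is the total length. Let $Y_s(t)$ be the number of sites of $\mathcal C_s$ at time $t$. The level $s=\infty$ is the contact process itself. We often omit the subscript $s$, and a prime on a function denotes differentiation in $s$.

We use the following properties; see Liggett (1999) for background.

**(2.A)** Connection events are positively correlated (Harris' inequality). Their joint law is invariant under translations, spatial reflection and time reversal.

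**(2.B)** Let $\mathcal C$ be the set reached at level $s$ from finitely many given points. Replace the marks in $\mathcal C$ and the arrows starting in $\mathcal C$ by those of an independent copy. Since membership of $\mathcal C$ is predictable, the new configuration has the original law. It is independent of $\mathcal C$ and of the marks and arrows that were removed. Every path avoiding $\mathcal C$ is a path of the new configuration.

**(2.C)** If arrows of total rate $\Delta<1/\chi$ are added, the new mean cluster size is at most $\chi/(1-\Delta\chi)$. This follows by splitting paths at the added arrows. Hence $\{\chi_s<\infty\}$ is open in $(s,\lambda)$, and $\chi_s$ is continuous there.

If $\chi_s<\infty$, then $\mathbf EY_s(t_0)<1$ for some $t_0$. The cluster is then dominated by a subcritical Galton–Watson process of pieces of duration $t_0$. For finite $s$, its size, duration, maximal population and radius therefore have all moments. This justifies the differentiations below, which use Russo's formula for Poisson processes.

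A *family* $S$ is a finite indexed collection of space-time points, each designated a source or a sink. We write $+$ for the union of families. A *graph* $H$ on $S$ is a set of source–sink pairs, and $E_H$ is the event that $x\to y$ for all $(x,y)\in H$. Let $\Gamma(S)$ be the event that $E_H$ occurs for some graph connecting all of $S$.

If $H$ has no isolated points and has components $H_1,\dots,H_j$, let $\kappa(H)$ be the joint cumulant of the indicators of $E_{H_1},\dots,E_{H_j}$. For $|S|\ge2$ define

$$
\Phi_s(S)=\sum_H(-1)^{|H|+|S|+1}\kappa(H), \tag{2.3}
$$

where the sum is over the graphs without isolated points. For example, with source $o$ and sinks $x,y$,

$$
\Phi(o,x)=G(x),\qquad \Phi(o,x,y)=\mathbf P\{o\to x,\ o\to y\}.
$$

**Theorem 2.1.** *Regard $z$ as a sink and $z^y=z+(y,0)$ as a source. Then*

$$
\Phi'(S)=a\sum_y\psi(y)\int\sum_{S_1+S_2=S}\Phi(S_1+z)\,\Phi(S_2+z^y)\,dz-\Lambda(S), \tag{2.4}
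$$

*where $S_1$ and $S_2$ are non-empty, and the loop term is*

$$
\Lambda(S)=a\sum_y\psi(y)\int\Phi(S+z+z^y)\,dz.
$$

*Proof.* Let $\varphi(S)$ be the probability that no source of $S$ is connected to a sink. Expand the product of the factors $1-1_{\{x\to y\}}$ and express moments through cumulants. This gives

$$
\varphi(S)=\sum_{\text{partitions of }S}\ \prod_{\text{blocks }B}\varphi^c(B),
$$

where $\varphi^c(B)=(-1)^{|B|+1}\Phi(B)$ for $|B|\ge2$ and $\varphi^c=1$ on singletons.

Put $\varphi^c(\emptyset)=0$. Then $\varphi=\exp\varphi^c$ for the commutative product $(f\circ h)(S)=\sum_{B\subset S}f(B)h(S\setminus B)$, whose unit we denote by $1$. Write $f_z(S)=f(S+z)$. Sorting partitions by the blocks of the added points gives

$$
\varphi_z=\varphi\circ\varphi^c_z,\qquad
\varphi_{zz^y}=\varphi\circ(\varphi^c_z\circ\varphi^c_{z^y}+\varphi^c_{zz^y}).
$$

An arrow from $z$ to $z^y$ is pivotal precisely when no source reaches a sink, some source reaches $z$, and $z^y$ reaches some sink. Since $z^y\not\to z$, this has probability

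$$
\varphi-\varphi_z-\varphi_{z^y}+\varphi_{zz^y}
=\varphi\circ\big[(\varphi^c_z-1)\circ(\varphi^c_{z^y}-1)+\varphi^c_{zz^y}\big].
$$

Russo's formula and the identity $\varphi'=\varphi\circ(\varphi^c)'$ now give (2.4). $\square$

The events $\{o\to z\}$ and $\{z^y\to x\}$ concern disjoint time intervals and are independent. Russo's formula therefore also shows that $\Lambda(o,x)\ge0$ and

$$
0\le G'\le a\,G*\psi*G. \tag{2.5}
$$

The next lemma controls the cumulants in (2.3). Its second part uses the size-bias argument familiar from Stein's method.

**Lemma 2.1.** *(i) If $H$ has at most two components, then $|\kappa(H)|\le\mathbf P(\Gamma(S))$. In particular, $|\Phi(S)|\le C\,\mathbf P(\Gamma(S))$ for $|S|\le5$.*

*(ii) Let $\mathcal P$ be a countable collection of families with the same index set, and let $H$ be a connected graph on that set. Put*

$$
\Gamma_l=\sum_{S_1,\dots,S_l\in\mathcal P}\mathbf P(\Gamma(S_1+\dots+S_l)).
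$$

*If $\Gamma_1<\infty$ and $\Xi=\sum_{S\in\mathcal P}h(S)1_{E_H(S)}$ with complex weights $|h|\le1$, then*

$$
\mathbf E|\Xi-\mathbf E\Xi|^4\le C(\Gamma_2^2+\Gamma_4).
$$

*Proof.* Let $\mathcal C$ be the set reached from the sources of a family $S_1$. If no sink of $S_2$ lies in $\mathcal C$, then all paths to these sinks avoid $\mathcal C$. By (2.A) and (2.B),

$$
0\le\operatorname{Cov}(1_{E_1},1_{E_2})\le\mathbf P(\Gamma(S_1+S_2)) \tag{2.6}
$$

whenever $E_i$ is $\Gamma(S_i)$, or is $E_{H_i}$ for a connected graph on $S_i$. This proves (i).

For (ii) we may assume that $\mathcal P$ is finite and $0\le h\le1$. Put $\bar\Xi=\Xi-\mathbf E\Xi$. Let $\Delta_S$ be the contribution to $\Xi$ of the families having a sink that is reached from a source of $S$. By (2.B), $\Xi-\Delta_S$ is at most a copy of $\Xi$ independent of $E_H(S)$. Consequently

$$
\begin{aligned}
\mathbf E\bar\Xi^4&=\mathbf E[\Xi\bar\Xi^3]-\mathbf E\Xi\;\mathbf E\bar\Xi^3\\
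&\le\sum_Sh(S)\,\mathbf E\big[\bar\Xi^3-(\bar\Xi-\Delta_S)^3;E_H(S)\big]\\
&\le\sum_S\mathbf E\big[5\bar\Xi^2\Delta_S+3\Delta_S^3;E_H(S)\big]
\le5\,\mathbf E[\bar\Xi^2W]+3\Gamma_4,
\end{aligned}
$$

where $W=\sum_{S_1,S_2}1_{\Gamma(S_1+S_2)}$. By (2.6), $\mathbf EW^2\le\Gamma_2^2+\Gamma_4$. The Cauchy–Schwarz inequality completes the proof. $\square$

## 3. Moment estimates

In this section, we bound connection probabilities in terms of three characteristics of the cluster. Put $u(t)=\mathbf EY(t)$, so that $\chi=\int u(t)\,dt$. The other two characteristics are

$$
\tau=\chi^{-1}\int tu(t)\,dt,\qquad n=\chi^{-1}\mathbf E|\mathcal C|^2.
$$

They measure the duration and the size of a large cluster. We also set

$$
Z=\frac\chi\tau,\quad w=\frac n\tau,\quad V=\frac n{\chi^2},\quad b=R\chi,\quad
g=\frac{w^2}{Zr^d}=\frac{V^2Z\chi^2}{r^d}. \tag{3.1}
$$

The number $g_s$ measures the strength of the interaction at level $s$. At level zero the cluster is a segment of exponential length. Thus $u_0(t)=e^{-t}$, $\chi_0=\tau_0=1$, $n_0=2$ and $g_0=4L^{-d}$.

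Integrating (2.4) gives

$$
(\log\chi)'=\alpha b-e_1,\quad(\log\chi\tau)'=2\alpha b-e_2,\quad(\log\chi n)'=3\alpha b-e_3. \tag{3.2}
$$

Here, with $t(x)$ the time of $x$,

$$
e_1=\frac1\chi\int\Lambda(o,x)\,dx,\quad
e_2=\frac1{\chi\tau}\int t(x)\Lambda(o,x)\,dx,\quad
e_3=\frac1{\chi n}\iint\Lambda(o,x,y)\,dx\,dy.
$$

These functions are continuous in $s$, and $e_1\ge0$. It follows that

$$
(\log Z)'=e_2-2e_1,\quad(\log V)'=3e_1-e_3,\quad(\log b)'=\alpha(b-1)-e_1. \tag{3.3}
$$

Let $\delta>0$ be a small constant depending only on $d$. We shall impose finitely many upper bounds on it, and the constants in this section do not depend on it. An interval $[0,\bar s]$ is called *regular* if

$$
1\le b_s\le1+\delta,\qquad |e_i(s)|\le\delta,\qquad Z_{s_1}\le2Z_s\qquad(0\le s_1\le s\le\bar s).
$$

On a regular interval, the logarithmic derivatives of $\chi,\tau,n$ are $\alpha,\alpha,2\alpha$ up to $O(\delta)$.

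We shall repeatedly use an elementary comparison. If $f(0)\le Ch(0)$, then

$$
f'\le\theta f+Ch\ \text{ and }\ (\log h)'\ge\theta+c\quad\text{imply}\quad f\le C_1h. \tag{3.4}
$$

We call $\theta$ and $(\log h)'$ the *two rates*, and quote them without their errors of order $\delta$. In every application their difference is at least a fixed fraction of the order of the moment. One choice of $\delta$ therefore serves for all moments.

**Lemma 3.1.** *On a regular interval,*

$$
\int t^ju(t)\,dt\le C_j\chi\tau^j,\qquad \sum_x|x|^2\int G(x,t)\,dt\le C\chi r^2, \tag{3.5}
$$

$$
\Big|\frac1\chi\int e^{i\omega t}u(t)\,dt-\frac1{1-i\omega\tau}\Big|\le C\delta^{1/4}. \tag{3.6}
$$

*Moreover, for all $\gamma,\rho,t>0$,*

$$
u(t)\le C_\gamma Z(1+t/\tau)^{-\gamma},\qquad\sum_{|x|>\rho}G(x,t)\le CZ(r/\rho)^{2/3}. \tag{3.7}
$$

*Proof.* By (2.5), the moments $\mu_j=\int t^ju$ satisfy $\mu_j'\le a\sum_i\binom ji\mu_i\mu_{j-i}$. The first bound in (3.5) holds for $j=0,1$ by definition. For $j\ge2$ it follows inductively from (3.4), with rates $2\alpha$ and $(j+1)\alpha$.

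By symmetry, the spatial moment $f$ in (3.5) satisfies $f'\le a(2\chi f+Cr^2\chi^2)$. Here the rates are $2\alpha$ and $\alpha+2$.

Fix $\omega$, and let $f$ and $f_0$ be the two terms in (3.6). They agree at level zero and have modulus at most one. Both satisfy $v'=\alpha(v^2-v)+O(\delta)$. Hence

$$
(f-f_0)'=\alpha(f+f_0-1)(f-f_0)+O(\delta).
$$

As long as $|\omega|\tau\le\delta^{1/2}$, (3.5) gives $|f-f_0|\le C\delta$. While $|\omega|\tau$ increases from $\delta^{1/2}$ to $2$, we use $\operatorname{Re}(f+f_0-1)\le1$. Gronwall's inequality loses a factor at most $C\delta^{-3/4}$ on this interval. Afterwards $\operatorname{Re}(f+f_0-1)\le-3/5+|f-f_0|$, so the bound $C\delta^{1/4}$ persists. This proves (3.6).

By (2.5), (3.6), Plancherel's identity and Young's inequality,

$$
\|u\|_2'\le C\delta^{1/4}\|u\|_2+C\chi\tau^{-1/2},\qquad
\|u\|_4'\le a\|u\|_{4/3}\|u\|_2.
$$

Thus (3.4) gives first $\|u\|_2\le C\chi\tau^{-1/2}$ and then $\|u\|_4\le C\chi\tau^{-3/4}$. For any function $0\le v\le u$ we obtain

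$$
a\|v*u\|_\infty\le a\|v\|_1^{1/3}\|u\|_4^{2/3}\|u\|_2\le CZ(\|v\|_1/\chi)^{1/3}.
$$

Take $v=u1_{[t/2,t]}$, for which $u*u(t)\le2\,v*u(t)$. Estimating $\|v\|_1$ by the $L^2$ bound and by (3.5), we get

$$
u'(t)\le a\,u*u(t)\le C_\gamma Z\min\{(t/\tau)^{1/6},(\tau/t)^\gamma\}. \tag{3.8}
$$

Next take $v=\sum_{|x|>\rho/3}G(x,\cdot)$. If the total displacement in (2.5) exceeds $\rho$, one of its three parts exceeds $\rho/3$. Hence

$$
\sum_{|x|>\rho}G'(x,t)\le CZ(r/\rho)^{2/3}. \tag{3.9}
$$

Now integrate (3.8) and (3.9) over the levels. Since $r$ and $\tau$ grow exponentially and $Z_{s_1}\le2Z_s$, this gives (3.7). $\square$

**Lemma 3.2.** *On a regular interval, for $j+k\ge1$,*

$$
U_{j,k}:=\sup_t\mathbf E\big[|\mathcal C|^jY(t)^k\big]\le C_{j,k}\,\chi\,n^{j+k-1}\tau^{-k}.
$$

*In particular, $\mathbf EY(t)^k\le C_kZw^{k-1}$.*

*Proof.* By (2.B), the set added to $\mathcal C$ by one new arrow is contained in an independent cluster started at its tip. Therefore the derivative of $\mathbf E[|\mathcal C|^jY(t)^k]$ is at most

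$$
a\sum_{(i,l)\ne(0,0)}\binom ji\binom kl\int\mathbf E\big[Y(v)|\mathcal C|^{j-i}Y(t)^{k-l}\big]\,\mathbf E\big[|\mathcal C|^iY(t-v)^l\big]\,dv. \tag{3.10}
$$

The bounds for $U_{1,0}$ and $U_{2,0}$ are definitions, and that for $U_{0,1}$ is in (3.7). Put $I=\int\mathbf EY(t)^2dt$. In the sense of upper derivatives, (3.10) gives

$$
\begin{aligned}
U_{1,1}'&\le a(\chi U_{1,1}+2U_{0,1}U_{2,0}),\\
I'&\le a(\chi I+2U_{0,1}U_{2,0}),\\
U_{0,2}'&\le aU_{0,1}(I+2U_{1,1}).
\end{aligned}
$$

With rates $\alpha$ and $2\alpha$, (3.4) yields $U_{1,1}+I\le C\chi n/\tau$. With rates $0$ and $\alpha$, it then yields the bound for $U_{0,2}$.

For $j+k\ge3$ use induction on $j+k$, and for a fixed sum on $k$. The integral in (3.10) is at most $U_{j-i+1,k-l}U_{i,l}$. The terms containing $U_{j,k}$ add up to $(j+1)a\chi U_{j,k}$, and all the others have the required order by induction. The two rates are $(j+1)\alpha$ and $(2j+k-1)\alpha$, so (3.4) applies. $\square$

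For a family with prescribed times, let $\operatorname{sp}(S)$ be the largest difference of those times. Let $\sum^*$ denote summation over the spatial positions of all its points but one.

**Theorem 3.1.** *On a regular interval, for $|S|=N\ge2$, $\gamma>0$ and $\rho\ge0$,*

$$
{\sum}^*\,\mathbf P(\Gamma(S))\,1_{\{\operatorname{diam}S\ge\rho\}}
\le C_{N,\gamma}Zw^{N-2}\Big(1+\frac{\operatorname{sp}(S)}\tau\Big)^{-\gamma}\Big(1+\frac\rho r\Big)^{-1/6}, \tag{3.11}
$$

*where the diameter is spatial. Consequently*

$$
|e_1|+|e_2|+|e_3|\le Cg. \tag{3.12}
$$

*At level zero, (3.12) holds whenever $\lambda\le2$.*

*Proof.* We adapt the inequality of Sidorenko (1994) comparing trees with stars; see also Levin and Peres (2017). It suffices to bound the sum of $\mathbf P(E_T)$ for a fixed spanning tree $T$. Let $d_i$ be its degrees.

Form a random graph on $\mathbb Z^d\times\{1,\dots,N\}$ by joining $(x,i)$ and $(y,j)$ when $ij\in T$ and the corresponding connection occurs at the prescribed times. By Lemma 3.2 and time reversal, its degrees satisfy $\mathbf E\deg^k\le CZw^{k-1}$.

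Give each homomorphism $\theta$ of $T$ into this graph the weight $\prod_i\deg(\theta_i)^{1-d_i}$. Summing out the leaves one at a time shows that the homomorphisms with a prescribed image of one directed edge have total weight one. Those with a prescribed image $v$ of one vertex therefore have total weight $\deg(v)$.

Let $\nu$ denote the expected weighted sum over the homomorphisms for which one chosen vertex has spatial position zero. On translation invariant functions, $\nu$ does not depend on the chosen vertex. Thus $\nu(\deg(\theta_i)^k)\le CZw^k$. Since $\sum(d_i-1)=N-2$, Hölder's inequality gives

$$
\nu\Big(\prod_i\deg(\theta_i)^{2(d_i-1)}\Big)\le CZw^{2(N-2)}.
$$

Choose an edge of $T$, with duration $t$, and a set $B\subset\mathbb Z^d$. The homomorphisms that preserve indices and give this edge a displacement in $B$ have $\nu$-measure at most $\sum_{x\in B}G(x,t)$. By the Cauchy–Schwarz inequality, their expected unweighted number is at most

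$$
Cw^{N-2}\Big(Z\sum_{x\in B}G(x,t)\Big)^{1/2}.
$$

Some edge has duration at least $\operatorname{sp}(S)/N$, and some edge has displacement at least $\operatorname{diam}S/N$. Apply the two bounds of (3.7) in turn and take their geometric mean. This proves (3.11).

Lemma 2.1(i), (2.2) and (3.11) bound each $|e_i|$ by $Ca\chi^{-1}r^{-d}Zw^2\tau^2=C\alpha bg$. At level zero the moment bounds used above are immediate. $\square$

## 4. The first correction to the branching approximation

In this section, we find the leading terms of the first two derivatives in (3.3). Put $\beta=d/2$. For $\sigma\le0$ and $k\in\mathbb R^d$ define

$$
\begin{aligned}
D_\sigma(k)&=\beta e^{-\beta\sigma}\exp\{-e^{2\sigma}|k|^2/2\},\\
A_\sigma(k)&=e^{-\beta\sigma}+\int_{-\infty}^\sigma[D_v(0)-D_v(k)]\,dv.
\end{aligned}
$$

The integral converges because $\beta<2$. We have $A_\sigma\ge e^{-\beta\sigma}$ and $\partial_\sigma A_\sigma=-D_\sigma$.

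Consider $N$ sources and sinks with times $t_i$ and momenta $k_i$, where $\sum k_i=0$. A *diagram* is an oriented tree with these points as its leaves. Edges point out of sources and into sinks. Every inner vertex has degree three, with at least one incoming and one outgoing edge. An edge of duration $t$ has weight $e^{-A_\sigma(k)t}1_{\{t>0\}}$, where $k$ is the sum of the momenta on one side of it.

Let $F^\infty_\sigma$ be the product of these weights, integrated over the inner times and summed over all diagrams. Differentiating a weight replaces it by $D_\sigma(k)$ times its convolution square. Cutting the diagram at that edge gives

$$
\partial_\sigma F^\infty_\sigma(S)=\sum_{S_1+S_2=S}D_\sigma(k_{S_1})\int F^\infty_\sigma(S_1+z)\,F^\infty_\sigma(S_2+\tilde z)\,dt. \tag{4.1}
$$

Here $k_{S_1}$ is the total momentum of $S_1$. The sink $z$ and the source $\tilde z$ both have time $t$, and they carry the balancing momenta.

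Now consider any sequence of models and levels $s_j\to\infty$ such that

$$
[0,s_j]\text{ is regular},\qquad\varepsilon_j\to0,\qquad g_{s_j}\to0,\qquad b_{s_j}\to1. \tag{4.2}
$$

Fix $M>0$. By (3.2), (3.3) and (3.12), we have $g\to0$ and $b\to1$ uniformly on $[s_j-M,s_j]$. Hence the values of $\chi,\tau,n$ at $s_j+\sigma$, divided by those at $s_j$, tend to $e^{\beta\sigma},e^{\beta\sigma},e^{2\beta\sigma}$.

With $Z,w,\tau,r$ evaluated at $s_j$, define

$$
F_\sigma=\frac1{Zw^{N-2}}{\sum}^*\,\Phi_{s_j+\sigma}\big((x_1,\tau t_1),\dots,(x_N,\tau t_N)\big)\,e^{i\sum_lk_l\cdot x_l/r}.
$$

Let $N\le5$ and $-M\le\sigma\le0$. For large $j$, Theorem 3.1 and the definition of $F^\infty$ give

$$
|F_\sigma|+|F^\infty_\sigma|\le C_\gamma e^{(N-2)\beta\sigma}\big(1+e^{-\beta\sigma}\operatorname{sp}\big)^{-\gamma}, \tag{4.3}
$$

with $C_\gamma$ independent of $M$. In the next two lemmas the momenta are fixed, and $o(1)$ refers to $j\to\infty$.

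**Lemma 4.1.** *For $2\le N\le5$, the functions $F_\sigma$ satisfy (4.1), integrated from $-M$ to $\sigma$, with an error $o(1)$ uniform in $\sigma\in[-M,0]$ and in the times. For $N=2$ the error is also $o(1)$ in $L^2$.*

*Proof.* In these units the first term of (2.4) is the right side of (4.1), with a coefficient tending to $D_\sigma$. Expand the loop term by (2.3). By Lemma 2.1(i), (2.2) and Theorem 3.1, graphs with at most two components contribute at most $C_Mg(1+\operatorname{sp})^{-2}$. This settles $N=2,3$.

For $N=4,5$ there are also graphs with three components. To treat them, replace $\sum^*$ by $|\mathcal B|^{-1}\sum_{x_1,\dots,x_N\in\mathcal B}$, where $\mathcal B$ is a cube of side $Kr$. By (3.11), this changes $F_\sigma$ and the first term of (2.4) by amounts that tend to zero as $K\to\infty$, uniformly in $j$ and in the times. It is therefore enough to estimate the localized loop term for fixed $K$.

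Write $\psi$ as a Fourier integral, whose total weight is at most $C_Mr^{-d}$. At each frequency and loop time, the spatial sum becomes the third cumulant of three variables $\Xi_1,\Xi_2,\Xi_3$ of the form in Lemma 2.1(ii), one for each component.

Graphs containing the pair $(z^y,z)$ contribute zero. We may thus assume that every component contains a point of $S$, which is confined to $\mathcal B$. Suppose the $i$th component has $N_i$ points and rescaled time span $\operatorname{sp}_i$. Since $r^dZ=w^2/g$, Theorem 3.1 gives

$$
\Gamma_l\le C_{K,M}\,g^{-1}w^{lN_i}(1+\operatorname{sp}_i)^{-8},\qquad l=2,4.
$$

Lemma 2.1(ii) then gives

$$
\|\Xi_i-\mathbf E\Xi_i\|_4\le C_{K,M}\,g^{-1/2}w^{N_i}(1+\operatorname{sp}_i)^{-2}.
$$

The third cumulant is bounded by the product of these norms, which is integrable in the loop time. As $\sum N_i=N+2$, the normalized contribution is at most

$$
C_{K,M}\,\frac{a\tau r^{-d}\,g^{-3/2}w^{N+2}}{r^dZw^{N-2}}=C_{K,M}\,a\chi\,g^{1/2}.
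$$

This tends to zero. $\square$

**Lemma 4.2.** *Fix $\sigma\le0$. For $N=2$, $F_\sigma\to F_\sigma^\infty$ in $L^1$ and $L^2$ as a function of the time difference. For $N=3,4,5$, the convergence is uniform in the times.*

*Proof.* Put $\theta=e^{-\beta M}$. We let first $j\to\infty$ and then $M\to\infty$.

Let $N=2$ and $\Delta=A_{-M}(k)-A_\sigma(k)$, so that $0\le\Delta\le\theta^{-1}-1$. Since $\|F_{-M}\|_1\le\theta+o(1)$, the exact solution of (4.1) starting from $F_{-M}$ is $\sum_{l\ge0}\Delta^lF_{-M}^{*(l+1)}$. By Lemma 4.1 and Gronwall's inequality, it differs from $F_\sigma$ by $o(1)$ in $L^2$. If $\theta f(\omega)$ is the Fourier transform of $F_{-M}$, this solution has transform

$$
\frac{\theta f(\omega)}{1-\theta\Delta f(\omega)}. \tag{4.4}
$$

By (3.5) and symmetry, replacing $k$ by zero changes $f$ by $O(e^{-2M})$. Also $\theta\Delta=1-\theta A_\sigma(k)+O(e^{-2M})$. Hence, for $|\theta\omega|\le1$,

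$$
\big|1-\theta\Delta f(\omega)-\theta(A_\sigma(k)-i\omega)\big|\le C\theta^2\omega^2+C_{k,\sigma}(\theta^2+e^{-2M})+o(1).
$$

Note that $e^{-2M}/\theta\to0$. Choose $c>0$ small in terms of $C$ alone. On $|\theta\omega|\le c$, the function (4.4) is bounded by a multiple of $(1+|\omega|)^{-1}$ and converges to $(A_\sigma(k)-i\omega)^{-1}$.

On $|\theta\omega|>c$, (3.6) keeps the denominator away from zero, provided $\delta$ is small. The $L^2$ norm of (4.4) on this set is then at most $C\|F_{-M}\|_2\le C\theta^{1/2}$. This proves convergence in $L^2$, and (4.3) gives it in $L^1$.

For $N\ge3$ we use induction. Put $W_\sigma=F_\sigma-F^\infty_\sigma$. In (4.1), the terms in which both $S_1$ and $S_2$ have at least two points converge uniformly, by induction and (4.3). In the other terms we may replace the two-point factor by its $L^1$ limit.

Thus $W$ satisfies a linear equation up to a uniformly small error. Solving it and applying Gronwall's inequality gives

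$$
W_\sigma=\prod_{i=1}^N(1+B_i*)\,W_{-M}+o(1). \tag{4.5}
$$

Here $B_i*$ is convolution in the $i$th time, forward for a sink and backward for a source, with

$$
B_i(t)=[A_{-M}(k_i)-A_\sigma(k_i)]\,e^{-A_\sigma(k_i)t}\le\theta^{-1}e^{-t},\qquad t>0.
$$

Expand the product in (4.5). By (4.3), every term with fewer than $N$ convolutions is $O(\theta^{N-2})$, and the remaining term is $O(\theta^{N-3})$. This suffices for $N=4,5$.

For $N=3$, write the three integration times in the remaining term as $v,v+h_2,v+h_3$. We have $\|B_i(\cdot+h)-B_i\|_1\le2|h|/\theta$. Setting $h_2=h_3=0$ in the factors $B_i$ therefore costs $O(\theta)$. What is left is at most

$$
\theta^{-3}\Big|\iint W_{-M}\,dh_2\,dh_3\Big|.
$$

At zero momenta the integral of $F^\infty_{-M}$ is $\theta^3$. That of $F_{-M}$ tends to $\theta^3$, by the definition of $n$ and, when there are two sources, by time reversal. Finally, (3.11) shows that restoring the fixed momenta changes the integral by a fraction of $\theta^3$ that tends to zero as $M\to\infty$. The same holds for $F^\infty_{-M}$ by its explicit form. $\square$

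**Theorem 4.1.** *There are constants $c_0,c_1>0$ with the following property. For every $\eta>0$ there is $\zeta>0$ such that, if $[0,s]$ is regular, $s\ge1/\zeta$ and $\max\{\varepsilon,g_s,b_s-1\}\le\zeta$, then at level $s$*

$$
|(\log Z)'-c_0g|+|(\log V)'+4c_0g|\le\eta g,\qquad u(\tau)\ge c_1Z. \tag{4.6}
$$

*Proof.* It suffices to compute limits along an arbitrary sequence satisfying (4.2). Write $A=A_0$ and

$$
[h]=(2\pi)^{-d}\int D_0(k)h(k)\,dk.
$$

Express $\psi$ in the loop term as a Fourier integral. By (2.2), (4.3) and Lemma 4.2, each $e_i/g$ converges to the corresponding integral of $F_0^\infty$. The uniform convergence in that lemma is needed here, because $z$ and $z^y$ have the same time.

Joining these two leaves turns a diagram into a graph with one cycle and a marked edge on the cycle. The marked edge has weight $te^{-At}$, and a directed cycle contributes zero. Every edge outside the cycle has momentum zero, so its weight $e^{-t}$ has integral and first moment equal to one.

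For $e_1$ and $e_2$ only one graph remains. In it the line from the source splits into two lines, one of them marked, which merge again. Thus

$$
\frac{e_1}g\to\Big[\int_0^\infty te^{-2At}dt\Big],\qquad
\frac{e_2-2e_1}g\to\Big[\int_0^\infty t^2e^{-2At}dt\Big]=\Big[\frac1{4A^3}\Big]=:c_0.
$$

For $e_3$ the cycle has two or three vertices. A cycle with two vertices is the preceding graph inserted in one of the three outer lines. Together these give three times the limit of $e_1/g$.

In a triangle the earliest vertex is attached to the source, and the two sinks can be attached in two ways. The edges have durations $t_1$, $t_2$ and $t_1+t_2$, and any one of them may be marked. Hence

$$
\frac{e_3-3e_1}g\to2\Big[\int_0^\infty\!\!\int_0^\infty2(t_1+t_2)e^{-2A(t_1+t_2)}dt_1dt_2\Big]=\Big[\frac1{A^3}\Big]=4c_0.
$$

In view of (3.3), this proves the first assertion.

For $N=2$ and zero momentum, $F_{-1}\ge0$. Lemmas 4.1 and 4.2 therefore give

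$$
\liminf_{j\to\infty}\frac{u(\tau)}Z\ge\int_{-1}^0D_\sigma(0)\,F^\infty_\sigma*F^\infty_\sigma(1)\,d\sigma>0.
$$

This proves the second assertion. $\square$

## 5. Critical exponents and large-scale limits

In this section, we follow the flow to infinity and return to the contact process. For $\xi_0=\{0\}$, put

$$
q(t)=\mathbf P\{\xi_t\ne\emptyset\},\qquad m(t)=\mathbf E|\xi_t|.
$$

Let $\ell(t)$ be the smallest $\rho\ge1$ such that $\mathbf E|\{x\in\xi_t:|x|\le\rho\}|\ge m(t)/2$. The total size of the infection is $|\mathcal C_\infty|=\int_0^\infty|\xi_t|\,dt$.

**Lemma 5.1.** *There are $L_0<\infty$ and $\varepsilon_0>0$ such that, for $L\ge L_0$ and $0\le\varepsilon\le\varepsilon_0$, some $\lambda_*\in[1,2]$ has the following properties. Every interval $[0,s]$ is regular, and $u_s(\tau_s)\ge c_1Z_s$ for large $s$. If $\varepsilon>0$, then for all large $s$ we have $g_s\asymp\varepsilon$ and*

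$$
(\log Z)'=\frac\varepsilon7+o(\varepsilon),\qquad(\log V)'=-\frac{4\varepsilon}7+o(\varepsilon), \tag{5.1}
$$

*with bounds on the errors that depend only on $d$ and $\varepsilon$. If $\varepsilon=0$, then $Z_s=s^{1/7+o(1)}$ and $V_s=s^{-4/7+o(1)}$ as $s\to\infty$.*

*Proof.* Take $\zeta\le\delta$ from Theorem 4.1 with $\eta=c_0/2$. Put $\hat g=g/b^2$. By (3.1),

$$
(\log\hat g)'=\varepsilon+2(\log V)'+(\log Z)'. \tag{5.2}
$$

Choose $g_*\le\zeta/4$ so small that $g\le4g_*$ in (3.12) implies $|e_i|\le\zeta/4$. Let $\varepsilon_0<\min\{\zeta,3c_0g_*\}$.

We first claim that, for large $L_0$, any interval $[0,\bar s]$ on which $1\le b\le1+\zeta$ is regular and has $\hat g\le g_*$. Consider the maximal initial interval on which these two conclusions hold. On it $|e_i|\le\delta/4$.

For $s\le1/\zeta$, (3.12) and (5.2) give $\hat g+|\log Z|\le C_\zeta L^{-d}$. For $s\ge1/\zeta$, Theorem 4.1 shows that $Z$ increases and

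$$
\varepsilon-8c_0g\le(\log\hat g)'\le\varepsilon-6c_0\hat g. \tag{5.3}
$$

Thus, for large $L_0$, we have $\hat g\le g_*/2$ and $Z_{s_1}\le3Z_s/2$ for $s_1\le s$ throughout the maximal interval. By continuity it is all of $[0,\bar s]$, which proves the claim.

Let $\lambda_*$ be the supremum of the $\lambda$ for which $b_s\le1+\zeta$ at all levels. By (2.C) and $b_0=\lambda$, we have $1\le\lambda_*\le1+\zeta$. The bound holds at $\lambda_*$ by monotone convergence.

Suppose that $b_s<1$ at some level when $\lambda=\lambda_*$. Then (2.C) gives $\chi_\infty<\infty$, also for slightly larger $\lambda$. So $b_s\to0$ uniformly for $\lambda$ near $\lambda_*$. By continuity and the maximality of $\lambda_*$, there is a finite level $\bar s$ with $b_{\bar s}=1+\zeta$.

By (3.3), $b$ decreases whenever it is below one. Hence $b\ge1$ on $[0,\bar s]$, and the claim applies. It gives $(\log b)'\ge\alpha\zeta-\zeta/4>0$ at $\bar s$, a contradiction. Thus $1\le b\le1+\zeta$ at all levels, and every interval is regular.

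From (5.3), $\limsup g\le C\varepsilon$, and $\liminf g\ge c\varepsilon$. Since $b$ is bounded, (3.3) forces $\alpha(b_s-1)\le\sup_{v\ge s}e_1(v)$. Hence also $\limsup(b-1)\le C\varepsilon$.

For $\varepsilon>0$ we may therefore apply Theorem 4.1 at all large levels with an $\eta=\eta(\varepsilon)$ that tends to zero with $\varepsilon$. Equation (5.2) becomes

$$
(\log\hat g)'=\varepsilon-\big(7c_0+O(\eta+\varepsilon)\big)\hat g.
$$

So eventually $c_0g=\varepsilon/7+o(\varepsilon)$, and (4.6) gives (5.1).

For $\varepsilon=0$ we have $g\to0$ and $b\to1$. The same argument gives $(1/\hat g)'\to7c_0$. Hence $c_0g\sim1/(7s)$, and (4.6) gives the last assertion. $\square$

**Lemma 5.2.** *Let $\lambda=\lambda_*$ and $p_s=\chi_s/n_s$. For all large $s$,*

$$
m(\tau_s)\asymp Z_s,\quad\ell(\tau_s)\asymp r_s,\quad q(\tau_s)\asymp p_s,\quad\mathbf P\{|\mathcal C_\infty|\ge n_s/2\}\asymp p_s. \tag{5.4}
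$$

*Moreover, $\lambda_*=\lambda_c$.*

*Proof. Mean population and radius.* Fix $t=\tau_s$. We have $m(t)\ge u_s(t)\ge c_1Z_s$. Since $|(\log Z)'|\le3\delta$, the right side of (3.8) at level $s+\sigma$ is at most $CZ_se^{-c|\sigma|}$. Integration over all levels gives $m(t)\le CZ_s$.

Let $1\le K\le r_s$. By (3.9), the part of this derivative coming from $|x|>Kr_s$ is also at most $CZ_{s+\sigma}(e^\sigma/K)^{2/3}$. By (2.2) and (2.5), the part coming from $|x|\le r_s/K$ is also at most $CZ_{s+\sigma}(Ke^\sigma)^{-d}$. Dominated convergence gives

$$
\lim_{K\to\infty}\limsup_{s\to\infty}\frac1{Z_s}\sum_{|x|\notin(r_s/K,\,Kr_s]}G_\infty(x,\tau_s)=0. \tag{5.5}
$$

Hence $\ell(\tau_s)\asymp r_s$.

*Lower bounds on the probabilities.* By Lemma 3.2 and the Cauchy–Schwarz inequality,

$$
q(\tau)\ge\frac{u(\tau)^2}{\mathbf EY(\tau)^2}\ge cp,\qquad
\mathbf P\{|\mathcal C_s|\ge n/2\}\ge\frac{(\chi n/2)^2}{\mathbf E|\mathcal C_s|^4}\ge cp.
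$$

*Upper bound on the total size.* Put $\Psi(y)=1-\mathbf E\exp\{-R_s|\mathcal C_s|y\}$. Lemma 3.2 gives

$$
\Psi(vp)\le p\,(bv-v^2/2+Cv^3).
$$

Fix $v\le1$ with $Cv\le1/8$, and require $\delta\le v/8$. Then $\Psi(vp)\le(1-v/4)vp$. By concavity and monotonicity, with $c_2=v/4$,

$$
\Psi(y)\le(1-c_2)y+p,\qquad y\ge0. \tag{5.6}
$$

A path leaves $\mathcal C_s$ for the last time through an arrow with label above $s$. Given $\mathcal C_s$, the number of such arrows starting in it is Poisson with mean $R_s|\mathcal C_s|$. We apply (2.B) to the paths from their tips, and then Harris' inequality. For $y=1-\mathbf Ee^{-|\mathcal C_\infty|/n}$ this gives

$$
y\le\Psi\big(y+1/(Rn)\big)\le\Psi(y+p).
$$

By (5.6), $y\le2p/c_2$. This proves the last relation in (5.4).

*Upper bound on survival.* Let $q_s(t)=\mathbf P\{Y_s(t)>0\}$. The same last-exit argument gives

$$
q(t+t_1)\le q_s(t_1)+\Psi(q(t))\le q_s(t_1)+p_s+(1-c_2)q(t). \tag{5.7}
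$$

For $s<s_1$ we also have

$$
q_{s_1}(3t)\le R_s\,q(t)\int_t^\infty u_{s_1}(v)\,dv+(1+R_s\chi_{s_1})\,q_s(t). \tag{5.8}
$$

The first term covers paths that use a label above $s$ during $[t,2t]$. On any other path, the last such arrow before time $t$, or else the origin, starts a path of level $s$ and duration at least $t$. This gives the second term.

Fix $\bar s$ and consider the finite numbers

$$
Q_1=\sup_{s\le\bar s}\frac{q(\tau_s)}{p_s},\qquad
Q_2=\sup_{s\le\bar s}\,\sup_{x\ge1}\frac{x^{10}q_s(x\tau_s)}{p_s}.
$$

If $\tau_{s_1}=K\tau_s$ with $K\ge3$, regularity gives $\chi_{s_1}\le K^2\chi_s$ and $p_s\le K^2p_{s_1}$. Levels with $\tau\le K$ contribute at most $C_K$ to either supremum, because $q_s(t)\le\mathbf P\{|\mathcal C_s|\ge t\}$.

Using (3.5) and (5.8) for $x\ge3$, and monotonicity for $x\le3$, we obtain

$$
Q_2\le C_K(Q_1+1)+CK^{-6}Q_2.
$$

A large fixed $K$ gives $Q_2\le C(Q_1+1)$.

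Next let $x\ge2$ be an integer. Apply (5.7) $x$ times, with $t_1=x\tau_s$, starting from $t=\tau_s$. With $K=1+x^2$ this yields

$$
Q_1\le C_x+4x^4\big[(1-c_2)^xQ_1+c_2^{-1}x^{-10}Q_2\big].
$$

A large fixed $x$ gives $Q_1\le C$, independently of $\bar s$. This completes the proof of (5.4).

*The critical value.* Since $p_s\to0$, the process dies out, so $\lambda_*\le\lambda_c$. On the other hand, $\chi_\infty\ge\sup_s1/R_s=\infty$. For a translation invariant contact process with summable rates, $\int_0^\infty\mathbf E|\xi_t|\,dt<\infty$ whenever $\lambda<\lambda_c$; see Aizenman and Jung (2007) or Swart (2018). Thus $\lambda_*=\lambda_c$. $\square$

In the next theorem, $f(t)=t^{\theta+o(\varepsilon)}$ means that the upper and lower limits of $\log f(t)/\log t$ differ from $\theta$ by at most $\varepsilon\eta(\varepsilon)$. The function $\eta$ depends only on $d$, and $\eta(\varepsilon)\to0$ as $\varepsilon\to0$.

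**Theorem 5.1.** *Let $d\in\{1,2,3\}$, $L\ge L_0$ and $0<\varepsilon=2\alpha-d\le\varepsilon_0$. The critical contact process with kernel (2.1) satisfies*

$$
\begin{aligned}
q(t)&=t^{-1+3\varepsilon/(7\alpha)+o(\varepsilon)},&
m(t)&=t^{\varepsilon/(7\alpha)+o(\varepsilon)},\\
\ell(t)&=t^{1/\alpha+\varepsilon/(7\alpha^2)+o(\varepsilon)},&
\qquad\mathbf P\{|\mathcal C_\infty|\ge t\}&=t^{-1/2+\varepsilon/(7\alpha)+o(\varepsilon)}.
\end{aligned}
$$

*For all large $t$, with constants depending only on $d$,*

$$
m(t)\asymp\varepsilon\,q(t)^2\ell(t)^d,\qquad\ell(t)^\alpha\asymp L^\alpha\,t\,m(t). \tag{5.9}
$$

*If instead $\varepsilon=0$, then $q(t)=t^{-1}(\log t)^{3/7+o(1)}$ and $m(t)=(\log t)^{1/7+o(1)}$ as $t\to\infty$.*

*Proof.* We have $\chi_s\asymp e^{\alpha s}$, and

$$
\tau=\chi/Z,\qquad p=1/(V\chi),\qquad n=V\chi^2.
$$

By (5.1), their exponential rates in $s$ are, up to $o(\varepsilon)$,

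$$
\alpha-\frac\varepsilon7,\qquad-\alpha+\frac{4\varepsilon}7,\qquad2\alpha-\frac{4\varepsilon}7.
$$

The rates of $Z$ and $r$ are $\varepsilon/7+o(\varepsilon)$ and $1$. Since $\tau$ and $n$ increase continuously to infinity, (5.4) gives the four exponents as ratios of these rates.

The relations (5.9) follow from $Z=gp^2r^d$ and $\chi=\tau Z$. The case $\varepsilon=0$ follows from $p=1/(VZ\tau)$ and Lemma 5.1. $\square$

We finally rescale the critical process by its own mass and length scales. Let $f\in C_c(\mathbb R^d)^+$ and $T>0$. Infect the sites of a Poisson process on $\mathbb Z^d$ with intensity

$$
\frac{f(x/\ell(T))}{q(T)\,\ell(T)^d}. \tag{5.10}
$$

For the resulting contact process, define

$$
X^T_t=\frac{q(T)}{m(T)}\sum_{x\in\xi_{tT}}\delta_{x/\ell(T)},\qquad g^T=\frac{m(T)}{q(T)^2\ell(T)^d}.
$$

**Theorem 5.2.** *Under the assumptions of Theorem 5.1 with $\varepsilon>0$, fix $t>0$. Every sequence $T\to\infty$ has a subsequence along which $g^T\to\bar g\asymp\varepsilon$ and, for every $f\in C_c(\mathbb R^d)^+$, the law of $X_t^T$ converges to a law $Q_t(f,\cdot)$ on the finite measures. The limit is self-dual:*

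$$
\int e^{-\bar g\langle h,\nu\rangle}Q_t(f,d\nu)=\int e^{-\bar g\langle f,\nu\rangle}Q_t(h,d\nu). \tag{5.11}
$$

*It does not have the branching property: for some $f_1$ and $f_2$,*

$$
Q_t(f_1+f_2,\cdot)\ne Q_t(f_1,\cdot)*Q_t(f_2,\cdot).
$$

*Proof.* In this proof constants may depend on $\varepsilon$ and $t$. Choose $s$ with $\tau_s=tT$. By (5.4) and regularity, $m(T),q(T),\ell(T)$ are comparable with $Z_s,p_s,r_s$.

The mean total mass of $X_t^T$ is at most $C\ell(T)^{-d}\sum_xf(x/\ell(T))$. Together with (5.5), this gives tightness. Under the natural coupling, the same bound with $|f_1-f_2|$ in place of $f$ controls the mean total variation distance between the measures for two initial functions. A diagonal argument and (5.9) now give the subsequence.

The quantity $\mathbf E\exp\{-g^T\langle h,X_t^T\rangle\}$ is the probability that there is no path between two independent Poisson sets. They lie at times $0$ and $tT$, and have the intensities (5.10) for $f$ and $h$. Time reversal gives (5.11).

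Let $U(f,h)$ be minus the logarithm of either side of (5.11). By Harris' inequality, a process started from $k$ sites is extinct at time $tT$ with probability at least $(1-q(tT))^k$. Hence

$$
U(f,h)\le C\int f(x)\,dx\qquad\text{for all }h. \tag{5.12}
$$

Now take $f=h\ge1$ on a large ball. Let $\mathcal N$ count the pairs of points of the two Poisson sets that are connected at level $s$. On the ball, the intensities are comparable with $1/w_s$. Since $r^dZ/w^2=1/g\asymp1$, the bound $u_s(\tau_s)\ge c_1Z_s$ and (3.7) give $\mathbf E\mathcal N\ge c$. By (2.6) and Theorem 3.1, $\mathbf E\mathcal N^2\le C$. Thus $\mathbf P\{\mathcal N>0\}$ is bounded below, and $U(f,h)>0$.

The branching property would make $U$ additive in its first argument. By (5.11) it would also be additive in the second, so that $U(f,kh)=kU(f,h)$ for all positive integers $k$. This contradicts (5.12). $\square$

## References

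Aizenman, M. and Jung, P. (2007). On the critical behavior at the lower phase transition of the contact process. *ALEA* **3**, 301–320.

Aizenman, M. and Newman, C.M. (1984). Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* **36**, 107–143.

Blanc-Renaudie, A. and Hutchcroft, T. (2026). Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

Chen, L.-C. and Sakai, A. (2008). Critical behavior and the limit distribution for long-range oriented percolation. I. *Probab. Theory Related Fields* **142**, 151–188.

Cox, J.T., Durrett, R. and Perkins, E.A. (2000). Rescaled voter models converge to super-Brownian motion. *Ann. Probab.* **28**, 185–234.

Dawson, D.A., Li, Z. and Zhou, X. (2004). Superprocesses with coalescing Brownian spatial motion as large-scale limits. *J. Theoret. Probab.* **17**, 673–692.

Duminil-Copin, H., Tassion, V. and Teixeira, A. (2018). The box-crossing property for critical two-dimensional oriented percolation. *Probab. Theory Related Fields* **171**, 685–708.

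Durrett, R. and Perkins, E.A. (1999). Rescaled contact processes converge to super-Brownian motion in two or more dimensions. *Probab. Theory Related Fields* **114**, 309–399.

Hinrichsen, H. and Howard, M. (1999). A model for anomalous directed percolation. *Eur. Phys. J. B* **7**, 635–643.

van der Hofstad, R. and Sakai, A. (2004). Gaussian scaling for the critical spread-out contact process above the upper critical dimension. *Electron. J. Probab.* **9**, 710–769.

van der Hofstad, R. and Sakai, A. (2010). Convergence of the critical finite-range contact process to super-Brownian motion above the upper critical dimension: the higher-point functions. *Electron. J. Probab.* **15**, 801–894.

Hutchcroft, T. (2025). Critical long-range percolation I, II, III. arXiv:2508.18807, 2508.18808, 2508.18809.

Janssen, H.K., Oerding, K., van Wijland, F. and Hilhorst, H.J. (1999). Lévy-flight spreading of epidemic processes leading to percolating clusters. *Eur. Phys. J. B* **7**, 137–145.

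Levin, D.A. and Peres, Y. (2017). Counting walks and graph homomorphisms via Markov chains and importance sampling. *Amer. Math. Monthly* **124**, 637–641.

Liggett, T.M. (1999). *Stochastic Interacting Systems: Contact, Voter and Exclusion Processes.* Springer, Berlin.

Mueller, C. and Tribe, R. (1995). Stochastic p.d.e.'s arising from the long range contact and long range voter processes. *Probab. Theory Related Fields* **102**, 519–545.

Polchinski, J. (1984). Renormalization and effective Lagrangians. *Nuclear Phys. B* **231**, 269–295.

Sakai, A. (2002). Hyperscaling inequalities for the contact process and oriented percolation. *J. Stat. Phys.* **106**, 201–211.

Sidorenko, A. (1994). A partially ordered set of functionals corresponding to graphs. *Discrete Math.* **131**, 263–277.

Slade, G. (2018). Critical exponents for long-range $O(n)$ models below the upper critical dimension. *Comm. Math. Phys.* **358**, 343–436.

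Swart, J.M. (2018). A simple proof of exponential decay of subcritical contact processes. *Probab. Theory Related Fields* **170**, 1–9.
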